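\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\wt{\mathop{\rm wt}}
\def\Stab{\mathop{\rm Stab}\nolimits}
\def\U{{\rm U}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ep{\epsilon}
\def\la{\lambda}
\def\th{\theta}
\def\si{\sigma}
\def\ze{\zeta}
\def\om{\omega}
\def\Om{\Omega}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\d{{\rm d}}
\def\pd{\partial}
\def\w{\wedge}
\def\an#1{\langle#1\rangle}
\begin{document}
\title{Counting special Lagrangian spheres in\\ $\U(1)$-invariant Calabi--Yau 3-folds}
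\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Special Lagrangian 3-folds (SL 3-folds) in an almost Calabi--Yau 3-fold $(X,\om,\Om)$ are the real 3-dimensional submanifolds on which $\om$ and $\Im(e^{-i\th}\Om)$ vanish, for a constant $\th$ called the phase. An SL 3-sphere is rigid, and survives small changes of $\om$. Under a large change it can become singular, and there is no general theory of what happens next. Joyce \cite{J1} conjectured that a count of the SL homology spheres in each homology class should nevertheless be independent of $\om$, and should jump by a definite rule when the complex structure crosses a wall.

We prove a version of this conjecture for the noncompact 3-folds
\begin{equation}
X=\bigl\{(u,v,x,y)\in\C^4:uv=P(x,y)\bigr\}.
\label{eqX}
\end{equation}
Here $P$ is a polynomial whose leading part $P_0$ is weighted homogeneous with an isolated singularity. The K\"ahler form $\om$ has bounded geometry and is invariant under $(u,v)\mapsto(e^{i\phi}u,e^{-i\phi}v)$, and is otherwise arbitrary. The SL equation then reduces to a curved form of the degenerate nonlinear Cauchy--Riemann equation of \cite{J2}.

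Let $\ga\in H_3(X,\Z)$ be a primitive class which lies on no wall and has nonzero intersection with some other class. Let $\cM$ be the space of all SL integral cycles in the class $\ga$, however singular. There are two main results.
\begin{itemize}
\item[(A)] Every open and closed subset of $\cM$ has an integer {\it weight}, which is unchanged when $\om$ is deformed. An embedded sphere has weight 1, and other embedded 3-folds have weight 0. The total weight $N(\ga)$ is independent of $\om$. This is Theorem \ref{thmA}.
\item[(B)] If $P_0$ is a simple singularity, of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$, then $N(\ga)$ is the Donaldson--Thomas invariant of the corresponding quiver, for a stability condition whose central charge is the period of $\Om$. That is, $N(\ga)=1$ if $\ga$ is the class of a stable object, and $N(\ga)=0$ otherwise. This is Theorem \ref{thmB}.
\end{itemize}

Sections \ref{s2} and \ref{s3} contain background on SL cycles and holomorphic discs. In \S\ref{s4} we count pseudoholomorphic discs in $\C^2$ with boundary on the curve $P=0$. At a level $a>0$ of the moment map these discs lift to SL 3-folds with boundary on the surface $v=0$. In \S\ref{s5} we let $a\to0$, show that the boundary disappears, and use the limit to define the weights and prove (A). No classification of singularities is needed.

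Section \ref{s6} finds the wall-crossing rule for simple singularities. We deform $P$ so that the periods on a given wall shrink, until the relevant discs concentrate near a singularity of smaller rank. This avoids both gluing and multiple covers. In \S\ref{s7} we compute all the counts for one $P$ by a maximum principle, and deduce (B).

The reduction to surfaces is due to Goldstein and Gross \cite{Go,Gr}, and the use of $a\ne0$ as a regularization is taken from \cite{J2} and its sequels. That SL spheres in \eqref{eqX} should correspond to discs or webs attached to the curve is an old idea in physics \cite{KL,GMN}. Shrinking a period resembles Denef's attractor flow \cite{De}. Discs were counted in a circle of complex structures, as here, by Lin \cite{Li} for elliptic K3 surfaces. The stability conditions in types $A$ and $D$ are those of Bridgeland and Smith \cite{BS}, see also \cite{Ik}, and the spectrum found in \S\ref{s73} was predicted in \cite{CNV}. Earlier results relating SL submanifolds to stability or to webs use enough symmetry to reduce to curves \cite{TY,LO}, or work near a degenerate limit \cite{CLL}. I know of no earlier proof that a count of SL 3-folds is invariant under large deformations when the equation remains a partial differential equation.

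Joyce suggested in \cite{J2} that compact SL 3-folds should be stable under large deformations even when singularities form. Result (A) confirms this in the presence of a circle symmetry, provided the singular cycles are counted too. We do not treat imprimitive classes or metrics without symmetry. Nor do we describe the singular cycles, or identify them as objects of a Fukaya category.

\section{Special Lagrangian geometry}
\label{s2}

\subsection{SL cycles}

\begin{dfn}
Let $X$ be a complex 3-fold with a K\"ahler form $\om$, metric $g$, and nonvanishing holomorphic 3-form $\Om$. Let $\psi>0$ be the function for which $\Om$ has the same length in $\tilde g=\psi^2g$ as $\d z_1\w\d z_2\w\d z_3$ has in $\C^3$. Then $\Re(e^{-i\th}\Om)$ is a calibration for $\tilde g$. It calibrates, with one orientation, exactly the 3-planes on which $\om$ and $\Im(e^{-i\th}\Om)$ vanish \cite{HL}. An {\it SL cycle} of phase $\th$ is a compactly supported integral current $T$ with $\pd T=0$ which is calibrated by this form. Its mass is $|\int_T\Om|$. We call $T$ {\it embedded\/} if it is a nonsingular embedded submanifold with multiplicity one.
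\end{dfn}

We use the compactness theorem for integral currents, the monotonicity formula and Allard's theorem \cite{Si}. By McLean's theorem and its extension to families \cite{Mc,J3}, an embedded SL 3-sphere is isolated among SL submanifolds, and extends to a locally unique family when $\om$ varies.

\begin{lem}
\label{isol}
Let $L$ be an embedded SL $3$-sphere, and $\om_s$ for $s\in[0,1]$ a smooth family of K\"ahler forms near $L$ which vanish on $L$. Then $L$ has a compact neighbourhood $U$ in which, for each $s$, it is the only SL cycle with its phase and mass. For $\om'$ close to $\om_0$ there is again exactly one such cycle in $U$, and it is an embedded sphere close to $L$.
\end{lem}

\begin{proof}
A sequence of such cycles in shrinking neighbourhoods of $L$ subconverges to a multiple of $L$, and the multiple is 1 by comparing masses. By Allard's theorem the convergence is smooth, so McLean's theorem applies. The last part follows in the same way, letting $\om'\to\om_0$.
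\end{proof}

\subsection{A class of $\U(1)$-invariant 3-folds}

Let $P_0(x,y)$ have an isolated critical point at 0, and be homogeneous of weight 1 for some positive weights on $x,y$. Let $P$ be $P_0$ plus terms of weight less than 1. Write $Y=\C^2$, $\Om_Y=\d x\w\d y$ and $C=\{P=0\}$, and suppose $C$ is nonsingular. It is then a Milnor fibre of $P_0$, and so is connected.

Define $X$ by \eqref{eqX}, with projection $\pi:X\to Y$ and holomorphic volume form $\Om=(2\pi i)^{-1}u^{-1}\d u\w\d x\w\d y$. It is homotopy equivalent to a bouquet of 3-spheres. We identify the fixed locus $\{u=v=0\}$ of $\U(1)$ with $C$. It lies in the nonsingular complex surface $S=\{v=0\}$. Taking the union of orbits over a 2-chain with boundary in $C$ gives isomorphisms
\[
\Ga:=H_3(X,\Z)\cong H_2(Y,C;\Z)\cong H_1(C,\Z).
\]
They identify the intersection forms $\an{\,,\,}$ up to sign, and identify the period $Z(\ga)=\int_\ga\Om$ with $\int_\ga\Om_Y$. We call $|Z(\ga)|$ the {\it mass} of $\ga$.

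\begin{dfn}
A class $\ga\in\Ga$ is {\it good\/} if $Z(\ga)\ne0$ and the only classes $\ga'$ with $Z(\ga')\in\R Z(\ga)$ are the integer multiples of $\ga$. It is {\it radical\/} if $\an{\ga,\Ga}=0$.

A K\"ahler form on $X$ is {\it admissible} if it is $\U(1)$-invariant, $g$ is complete with bounded curvature and positive injectivity radius, and $\log\psi$ and its gradient are bounded. An {\it admissible family} is a smooth family $\om_s$, $s\in[0,1]$, for which these bounds are uniform.
\end{dfn}

For example, invariant asymptotically conical metrics with $|\Om|$ asymptotically scale-invariant are admissible, and so are all their compactly supported invariant deformations. For $P_0=y^3-x^m$ with $m=3,4,5$ these include complete Ricci-flat metrics \cite{CS,CH}.

For admissible $\om$, calibrated currents have bounded mean curvature. So the monotonicity formula gives the following {\it diameter bound}. Let $T$ be calibrated with mass at most $A$, and let $E$ be a connected subset of its support such that $\pd T=0$ within distance 1 of $E$. Then the diameter of $E$ is bounded in terms of $A$.

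Let $\mu$ be the moment map which vanishes on $C$ and increases with $|u|$.

\begin{prop}
\label{red}
Let $\om$ be admissible.
\begin{itemize}
\item[\rm(a)] The map $(\pi,\mu)$ induces a homeomorphism $X/\U(1)\to Y\times\R$.
\item[\rm(b)] For $a>0$, reduction at $\mu=a$ gives a K\"ahler metric $h_a$ on $Y$. A surface on which its K\"ahler form and $\Im(e^{-i\th}\Om_Y)$ vanish lifts to an SL $3$-fold in $\mu^{-1}(a)$. Points of $C$ lift to circles in $S$.
\item[\rm(c)] A connected embedded SL cycle $L$ is $\U(1)$-invariant and lies in $\mu^{-1}(0)$. Its image in $Y$ is an embedded surface which meets $C$ exactly in its boundary, and the boundary is nonempty.
\end{itemize}
\end{prop}

\begin{proof}
Each end of each fibre of $\pi$ has infinite area, by monotonicity. So $\mu$ increases from $-\infty$ to $\infty$ along each fibre, giving (a). For (b), $\U(1)$ acts freely on $\mu^{-1}(a)$, and the contraction of $\Om$ with its generator is $\pi^*\Om_Y/2\pi$.

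For (c), the action moves $L$ through SL 3-folds, so $\d\mu|_L$ is harmonic for a conformally rescaled metric. Hence $\mu|_L$ is constant and $L$ is invariant. If $L$ had no fixed points then $\pi(L)$ would be a closed surface with nonzero period, although $\Om_Y$ is exact. So $\mu|_L=0$. The fixed points on $L$ form circles, along which the tangent planes have the form $\{v=c\bar u\}\times\R$ with $c\ne0$. These circles give the boundary.
\end{proof}

\section{Background material on holomorphic discs}
\label{s3}

Let $C$ be a Lagrangian surface in an exact symplectic 4-manifold $Y$, and $J$ a tame almost complex structure. A {\it disc} is a nonconstant $J$-holomorphic map $f:(D^2,\pd D^2)\to(Y,C)$. We need four standard results.
\begin{itemize}
\item[(D1)] {\it Monotonicity} \cite{Sk}. Suppose $J$ and $C$ have bounded geometry on the scale $r$ in a ball of radius $r$ centred on a point of a disc. Then the disc has area at least $cr^2$ in this ball.
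\item[(D2)] {\it Compactness} \cite{Fr}. Discs of bounded area in a compact set, for a convergent sequence of data, subconverge to a connected union of discs with the same total class. If there is only one disc in the limit, the convergence is smooth after reparametrization.
\item[(D3)] {\it Decomposition} \cite{La}. A disc is somewhere injective unless its class is a sum of two or more classes of discs, repetitions being allowed.
\item[(D4)] {\it Transversality and orientation} \cite{MS,FO}. For a generic $k$-parameter family of $J$, the somewhere injective discs of Maslov index zero, modulo reparametrization, form a manifold of dimension $k-1$. An orientation and spin structure on $C$ orient these manifolds, compatibly with cobordisms.
\end{itemize}

\section{Counting discs}
\label{s4}

\subsection{Definition of the count}

\begin{dfn}
Let $h$ be a Hermitian metric on $Y$, with 2-form $\om_h$. The forms $\om_h$, $\Re(e^{-i\th}\Om_Y)$ and $\Im(e^{-i\th}\Om_Y)$ are self-dual and orthogonal, so each determines an almost complex structure. Write $J(h,\th)$ for that determined by the symplectic form $\Re(e^{-i\th}\Om_Y)$. Its complex lines are the planes on which the other two forms vanish. We rescale $h$ conformally to be the associated metric when measuring lengths and areas.
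\end{dfn}

As $\Om_Y|_C=0$, the curve $C$ is Lagrangian. A $J(h,\th)$-disc in the class $\ga$ has $Z(\ga)=e^{i\th}\cdot\text{area}$, so $\ga$ determines $\th$. Its Maslov index is zero, since the other two forms combine to give a trivialization of the canonical bundle of $J(h,\th)$ which is real on $C$.

Fix a Hermitian metric $h_0$ on $Y\setminus\{0\}$ whose conformal class is invariant under the weighted dilations. Call $h$ {\it standard\/} if $h=h_0$ outside a compact set. Standard metrics form a convex set.

\begin{lem}
\label{bounds}
Let $(P,h)$ vary in a compact family, with $C$ nonsingular and $h=h_0$ outside a fixed compact set.
\begin{itemize}
\item[\rm(a)] The areas of discs have a positive lower bound. Discs of bounded area lie in a compact set.
\item[\rm(b)] Locally in $P$, the class of any disc satisfies $\|\ga\|\le K|Z(\ga)|$, for a fixed norm on $\Ga\otimes\R$ and a constant $K$.
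\end{itemize}
\end{lem}

\begin{proof}
Dilating a distant region back to unit scale takes $C$ close to the curve $P_0=0$, which is nonsingular away from 0. So by (D1) a disc through a distant point has large area, and (a) follows. Each class in $H^1(C,\R)$ is represented by a form which is a multiple of the angular form on each end. This extends to a 1-form on $Y$ with bounded exterior derivative. Stokes' Theorem gives (b).
\end{proof}

Orient $C$ as a complex curve. The equation $\Om_Y=\d P\w\varpi$ defines a nonvanishing 1-form $\varpi$ on $C$, and hence a spin structure. Over a contractible open subset of $Y$, this spin structure does not depend on the choice of defining function $P$.

\begin{dfn}
\label{count}
Let $h$ be standard, $Z(\ga)\ne0$ and $\th_0=\arg Z(\ga)$. Call $\ga$ {\it indecomposable} for $(P,h)$ if it is not a sum of two or more classes of $J(h,\th_0)$-discs. By (D2) this is an open condition on $(P,h)$, and it implies that the space $\cD(P,h,\ga)$ of discs in the class $\ga$, modulo reparametrization, is compact.

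Let $\cV\subseteq\cD(P,h,\ga)$ be open and closed. Take a small generic perturbation $J_\th$ of the family $J(h,\th)$, for $\th$ in a short closed interval about $\th_0$. Define $n(\cV)\in\Z$ to be the number of pairs $(\th,[f])$, counted with signs, where $f$ is a $J_\th$-disc in the class $\ga$ close to $\cV$.
\end{dfn}

By (D2), for small perturbations $\ga$ is not a sum of two or more classes of $J_\th$-discs, and all $J_\th$-discs in the class $\ga$ lie close to $\cD(P,h,\ga)$, with $\th$ close to $\th_0$. So (D3) and (D4) show that the pairs counted form a compact oriented 0-manifold. The same argument with one more parameter gives a compact oriented cobordism. This proves:

\begin{prop}
\label{cob}
The number $n(\cV)$ is well defined, and depends only on the data near the discs in $\cV$. Suppose $\ga$ is indecomposable along a path $(P_s,h_s)$, and $\cV$ is open and closed in $\bigcup_s\{s\}\times\cD(P_s,h_s,\ga)$. Then $n(\cV_s)$ is independent of $s$.
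\end{prop}

A good class is indecomposable for every $h$. So for good $\ga$ the integer
\begin{equation}
N(P,\ga)=n\bigl(\cD(P,h,\ga)\bigr)
\label{eqN}
\end{equation}
is independent of $h$. It is also unchanged along any path of polynomials on which $\ga$ remains indecomposable.

\subsection{An example}

Let $P=\ep-xy$ with $\ep>0$, and $D_0=\{y=\bar x,\ |x|^2\le\ep\}$, oriented by $x$. The phase of $D_0$ is $-\pi/2$.

\begin{lem}
\label{model}
Let $h$ be a K\"ahler metric on an open set $V\supset D_0$, for which $\nu=\frac12(|x|^2-|y|^2)$ is a moment map of the action $(x,y)\mapsto(e^{i\phi}x,e^{-i\phi}y)$. Then $D_0$ is the only disc in $V$ with its period. It is cut out transversely in the family $J(h,\th)$, and its sign is independent of $h$.
\end{lem}

\begin{proof}
Put $G=\Re(e^{-i\th}xy)$. For some function $\kappa>0$ and choice of sign, the form $\om_h\pm i\kappa\Im(e^{-i\th}\Om_Y)$ has type $(2,0)$ for $J(h,\th)$. Contracting with the generator of the action shows that $\d\nu=\pm\kappa\,{*\d G}$ on any disc. As $G$ is constant on the boundary,
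\[
\int\kappa|\d G|^2=\pm\int\d\nu\w\d G=0 .
\]
So a disc of phase $-\pi/2$ lies in a set $\{\nu=c,\ \Im xy=0\}$. For $c\ne0$ this is a holomorphic cylinder on which $\Re xy$ has no critical points. Since $\Re xy=\ep$ on the boundary, this contradicts the open mapping theorem. For $c=0$ it is the union of the planes $y=\pm\bar x$. Then the disc covers $D_0$, with degree 1 by its period.

Let $(\xi,\dot\th)$ be an infinitesimal deformation of $D_0$. The variations $\dot\nu=\d\nu(\xi)$ and $\dot G=\d G(\xi)+\dot\th|x|^2$ satisfy the same linear system, and $\dot G=\dot\th\ep$ on the boundary. So they are constant. Both vanish at the origin, where $\d\nu=\d G=0$. Hence $\dot\th=0$ and $\xi$ is tangent to $D_0$. As the expected dimension is zero, this proves transversality. The metrics considered form a convex set, so the sign is constant.
\end{proof}

We normalize the orientations in (D4) so that this sign is $+1$. Taking $h$ flat, and using the rotations of $x$ and the map $(x,y)\mapsto(y,-x)$, we see that $N(\ep-xy,\ga)=1$ for all $\ep\in\C\setminus\{0\}$ and both generators $\ga$ of $\Ga\cong\Z$.

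\section{Counting special Lagrangian 3-folds}
\label{s5}

\subsection{The limit $a\to0$}

By Proposition \ref{red}(b), a $J(h_a,\th)$-disc $f$ lifts to a calibrated current $T_f$ in $\mu^{-1}(a)$ with boundary in $S$. The mass of $T_f$ is the area of $f$. The metrics $h_a$ degenerate along $C$ as $a\to0$, so we take limits in $X$ rather than in $Y$.

\begin{prop}
\label{limit}
Let $W\subseteq Y$ be open. Let $\om_k$ be invariant K\"ahler forms converging smoothly to a K\"ahler form $\om$ near $\pi^{-1}(W)\cap\mu^{-1}(0)$, and let $a_k\to0_+$. Suppose $f_k$ are discs of bounded area and phase $\th$, for metrics which agree on $W$ with the reduction of $\om_k$ at level $a_k$.

Then over $W$ a subsequence of the lifts $T_k$ converges to a calibrated integral current $T$ with $\pd T=0$. The supports converge locally in the Hausdorff sense. If the $f_k$ lie in a compact subset of $W$ and have class $\ga$, then $T$ is an SL cycle in the class $\ga$.
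\end{prop}

\begin{proof}
We first prove a monotonicity formula at points $p\in S$. Choose holomorphic coordinates centred at $p$ in which $S$ is linear, $\Om=\d z_1\w\d z_2\w\d z_3$, and $\tilde g$ is Euclidean up to $O(|z|)$. Let $\be$ be one third of the contraction of $\Re(e^{-i\th}\Om)$ with the radial vector field. Then $\d\be=\Re(e^{-i\th}\Om)$ and $\be|_S=0$. Write $m(r)$ for the mass of $T_k$ in $|z|<r$. As $\pd T_k$ lies in $S$, Stokes' Theorem gives
\[
m(r)\le\tfrac13r(1+Kr)\,m'(r)
\]
for almost all small $r$. So $e^{3Kr}r^{-3}m(r)$ is increasing. The constants are locally uniform in $p$ and uniform in $k$.

This has two consequences. First, $m(r)\le K'r^3$. So the mass of $T_k$ within distance $r$ of a compact part of the surface $C\subset S$ is $O(r)$. Second, $m(r)\ge cr^3$ if $p$ lies over $f_k(\pd D^2)$ in the support of $T_k$. Indeed $f_k$ is an immersion at all but finitely many points, so $T_k$ has density at least $\frac12$ at a dense set of such $p$. Together with interior monotonicity, this gives a lower bound $cr^3$ for the mass in small balls about every point of the support.

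Pass to a weak limit $T$. The mass measures also converge, since they are obtained by evaluating the calibration. Thus $T$ is calibrated, has no mass on $C$, and its support is the limit of the supports. The boundaries of the $T_k$ tend to $C$, so $T$ is integral without boundary away from $C$. Hence $T$ is integer rectifiable, and $\pd T$ is a locally flat 2-cycle supported in $C$. By the constancy theorem \cite[4.1.31]{Fe} it is locally a constant multiple of $C$. For a cutoff function $\chi\ge0$ we have $\pd T(\chi\om)=T(\d\chi\w\om)=0$, as $T$ is Lagrangian. But $\om$ is positive on $C$. So $\pd T=0$.

For the last part, $T_k$ becomes a cycle in the class $\ga$ after adding a chain in $S$ close to $C$. Every class in $H^3(X,\R)$ has a representative vanishing near $C$, and $\Ga$ has no torsion. So $[T]=\ga$.
\end{proof}

Now fix a good class $\ga$ which is not radical, and an admissible family $\om_s$. Write $\cM(\om_s,\ga)$ for the set of SL cycles in the class $\ga$, with the weak topology. Each such cycle has connected support, as $\ga$ is good. It meets a fixed compact cycle with which $\ga$ has nonzero intersection. By the diameter bound, $\cM=\bigcup_s\{s\}\times\cM(\om_s,\ga)$ is compact.

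\begin{lem}
\label{conf}
There is $R>0$ with the following property. Let $h$ be any standard metric which agrees on the ball $B_{2R}\subset Y$ with the reduction of $\om_s$ at level $a$. If $a>0$ is small, then all discs in $\cD(P,h,\ga)$ lie in $B_R$. As $a\to0$ their lifts approach $\cM$, uniformly in $s$.
\end{lem}

\begin{proof}
Choose a closed curve $K_0\subset C$ with $\an{\ga,K_0}\ne0$. The boundary of every disc in the class $\ga$ meets $K_0$. Let $d$ be the diameter bound for mass $|Z(\ga)|$. Choose $R$ so that $\pi^{-1}(B_R)$ contains the $(d+2)$-neighbourhood of $K_0$ in $X$ for every $s$.

Suppose that discs leave $B_R$ for a sequence $a_k\to0$. Apply Proposition \ref{limit} with $W=B_{2R}$. By Hausdorff convergence, the support of the limit contains a connected set joining $K_0$ to $\pi^{-1}(\pd B_R)$. This contradicts the diameter bound. The last claim now follows from Proposition \ref{limit}.
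\end{proof}

\subsection{The weights}

\begin{dfn}
\label{weight}
Let $\cU\subseteq\cM$ be open and closed. Choose disjoint neighbourhoods of the compact sets $\cU$ and $\cM\setminus\cU$ in the space of pairs $(s,T)$, where $T$ is a current. By Lemma \ref{conf}, for small $a$ the lift of every disc lies in one of the two. The discs whose lifts lie in the first form an open and closed set $\cV$. Define the {\it weight\/} $\wt(\cU_s)=n(\cV_s)$.
\end{dfn}

By Proposition \ref{cob} this does not depend on the small number $a$ or on the other choices. Taking a constant family defines weights for a single $\om$. We can now prove our first main result.

\begin{thm}
\label{thmA}
Let $\om$ be an admissible K\"ahler form on $X$, and $\ga$ a good class which is not radical. Then $\cM(\om,\ga)$ is compact, and the weights of its open and closed subsets have the following properties.
\begin{itemize}
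\item[\rm(a)] They are additive under disjoint unions.
\item[\rm(b)] For an admissible family $\om_s$ and an open and closed subset $\cU$ of $\cM$, the weight $\wt(\cU_s)$ is independent of $s$.
\item[\rm(c)] An embedded $3$-sphere is an isolated point of weight $1$. An open and closed set consisting of embedded $3$-folds other than spheres has weight $0$.
\item[\rm(d)] The total weight is $N(P,\ga)$. So it is independent of $\om$, and is constant along any path of polynomials $P$ on which $\ga$ stays good.
\end{itemize}
\end{thm}

\begin{proof}
Parts (a), (b) and (d) follow from Definition \ref{weight}, Proposition \ref{cob} and \eqref{eqN}. It remains to prove (c).

Suppose lifts of discs $f_k$ converge to an embedded $L$. Let $\Sigma'$ be $\pi(L)$ with small collars of its boundary circles removed. By Allard's theorem the convergence is smooth over $\Sigma'$, with multiplicity one. So $\Sigma'$ is diffeomorphic to a subsurface of the interior of $D^2$. If it had more than one boundary circle, one of them would bound a disc in the complement of this subsurface. By Hausdorff convergence, $f_k$ would map that disc into a thin neighbourhood of the corresponding collar. But the circle is not contractible there. Hence $\pi(L)$ is a disc and $L$ is a sphere. This proves the second claim in (c).

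Now let $L$ be an embedded sphere. It is isolated by Lemma \ref{isol} and monotonicity. By Proposition \ref{red}(c) the action on $L$ is free apart from fixed circles. So $D=\pi(L)$ is a disc, and the action is the standard one on $S^3$ fixing a circle. Let $V$ be a small contractible neighbourhood of $D$ meeting $C$ in an annulus. The class of $D$ generates $H_2(V,C\cap V)$, so it is indecomposable in $V$. For small $a$, the weight of $L$ is the count of discs in $V$ in this class.

This local count is unchanged under two kinds of deformation of $\om$ through invariant K\"ahler forms near $L$. The first kind are the small deformations. The second are those along which $L$ stays Lagrangian, with $V$ chosen small enough. In both cases Lemma \ref{isol} and Proposition \ref{limit} show that for small $a$ no disc in $\overline V$ reaches $\pd V$, so Proposition \ref{cob} applies.

As $X$ is Stein with $H^2(X,\R)=0$, the form $\om$ has an invariant K\"ahler potential. Approximating this potential, we may suppose that $\om$ is real analytic near $L$. Then $L$ is real analytic. Consider the model
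\[
X_0=\{uv=\ep-xy\},\qquad L_0=\{v=\bar u,\ y=\bar x\}\subset X_0,\qquad 2\pi\ep=|Z(\ga)|.
\]
By Moser's argument there is an equivariant real analytic diffeomorphism $L\to L_0$ matching the volume forms given by the calibrations. It extends to an equivariant biholomorphism $\Phi$ between neighbourhoods, which matches the holomorphic volume forms up to a constant phase.

We may take the neighbourhoods to have connected fibres over $Y$. Invariant holomorphic functions are constant on these fibres. So $\Phi$ descends to a biholomorphism from a neighbourhood of $D$ to one of $D_0$. This matches the curves, the spin structures, and the forms $\Om_Y$ up to a phase.

Let $\om'$ be the pull-back by $\Phi$ of the Euclidean K\"ahler form of $\C^4$. Then $L$ is Lagrangian for each $(1-s)\om+s\om'$, so we may compute the weight using $\om'$. The reductions of $\om'$ satisfy the hypothesis of Lemma \ref{model}. Hence the weight is 1.
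\end{proof}

If all the cycles in $\cM(\om,\ga)$ are embedded then the spheres form an open and closed subset, by Allard's theorem. So we have:

\begin{cor}
\label{corA}
In the situation of Theorem {\rm\ref{thmA}}, if $N(P,\ga)\ne0$ then $\ga$ contains an SL cycle for every admissible $\om$. If all the SL cycles in $\ga$ are embedded, then exactly $N(P,\ga)$ of them are spheres.
\end{cor}

\section{Wall-crossing for simple singularities}
\label{s6}

\subsection{Periods and walls}

From now on $P_0$ is one of
\begin{gather*}
A_n:\ y^2-x^{n+1},\qquad D_n\ (n\ge5):\ xy^2-x^{n-1},\qquad E_7:\ y^3-x^3y,\\
D_4,E_6,E_8:\ y^3-x^m\ \text{ for }m=3,4,5.
\end{gather*}
Let $P_t=P_0+\sum t_j\varphi_j$ for $t\in M=\C^n$, where the monomials $\varphi_j$ form a basis of the Jacobian ring. In type $D_n$ with $n\ge5$ we use $1,x,\dots,x^{n-2},y$. Let $\Delta$ be the set of $t$ for which $C_t=\{P_t=0\}$ is singular, and $M^\circ=M\setminus\Delta$. The lattices $\Ga$ form a local system of rank $n$ on $M^\circ$, with periods $Z_t$. We write $N(t,\ga)$ for $N(P_t,\ga)$.

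The dilations give an action of $\R_+$ on $M$, which we normalize so that $Z_{\la\cdot t}=\la Z_t$. Fix a continuous function $|t|$, positive for $t\ne0$, with $|\la\cdot t|=\la|t|$. For $t\ne0$ write $\hat t=|t|^{-1}\cdot t$. We use the following classical facts.
\begin{itemize}
\item[(P1)] The vanishing cycles of nodal curves span $\Ga$, and form one monodromy orbit up to sign \cite{AGV}. So none is radical if $n\ge2$.
\item[(P2)] The map $t\mapsto Z_t$ is a local biholomorphism from $M^\circ$ to ${\rm Hom}(\Ga,\C)$ \cite{VG}.
\item[(P3)] Let $t_*\ne0$. The singular points of $C_{t_*}$ are simple, with total rank less than $n$. Their vanishing lattices $\Ga_l$ give a primitive orthogonal direct sum $\bigoplus\Ga_l\subset\Ga$ \cite{AGV}. For $t$ near $t_*$ there are holomorphic coordinates near the $l$th singular point, depending holomorphically on $t$, in which $\Om_Y$ is standard and $C_t$ is the member with parameter $\tau_l(t)$ of the family above for that singularity \cite{Gi,CV}. Here $\tau_l(t_*)=0$, and $(\tau_l)$ is a submersion.
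\end{itemize}

\begin{dfn}
Call $t\in M^\circ$ {\it generic} if every primitive class is good. For a primitive sublattice $\La\subseteq\Ga$ of rank 2, the {\it wall\/} $W_\La$ is the real hypersurface on which $Z_t(\La)$ spans a real line. A point of a wall is {\it simple} if it lies on no other wall and $Z_t$ is injective. A path is {\it generic} if its endpoints are generic, all its points are generic or simple, and it crosses walls transversely. For generic $t$ put
\[
\cB_t=\{\ga\in\Ga\ \text{primitive}:N(t,\ga)\ne0\}.
\]
\end{dfn}

By (P2), any path with generic endpoints can be perturbed to a generic path. Near a simple point of $W_\La$, Lemma \ref{bounds} leaves only finitely many possible decompositions of a given primitive $\ga$. So $N(t,\ga)$ is locally constant there if $\ga\notin\La$. If $\ga\in\La$ it is locally constant on each side of the wall. This defines two subsets $\cB^\pm\subset\La$.

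\begin{lem}
\label{local}
For each $t_*\ne0$ there is $\ep>0$ such that the following holds for generic $t$ near $t_*$ and primitive $\ga$ of mass less than $\ep$. If $\ga\in\Ga_l$ then $N(t,\ga)$ equals the count $N(\tau_l(t),\ga)$ for the $l$th singularity. If $\ga$ lies in no $\Ga_l$ then $N(t,\ga)=0$.
\end{lem}

\begin{proof}
Choose $h$ to agree, on a ball about each singular point, with a fixed standard metric for the corresponding family in (P3). Outside smaller balls the curves are uniformly nonsingular. By (D1), discs of small area lie in the smaller balls, both for $C_t$ and for the local families. So the moduli spaces and their orientations agree.
\end{proof}

For $t\in M^\circ$ and a phase $\th$, define the {\it flow} $t(s)$ by $t(1)=t$ and
\begin{equation}
e^{-i\th}Z_{t(s)}=s\Re(e^{-i\th}Z_t)+i\Im(e^{-i\th}Z_t),
\label{flow}
\end{equation}
for $s$ in a maximal interval $(s_0,1]$ with $s_0\ge0$. By (P2) this is the flow of a smooth vector field on $M^\circ$, with time $\log s$. It changes periods by a real linear automorphism of $\C$. So it preserves generic points, walls and the counts $N$, as does the action of $\R_+$.

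\subsection{Quadratic differentials}

In types $A_n$ with $n\ge2$ and $D_n$ with $n\ge5$, completing the square in $y$ presents $C_t$ as the spectral cover of a quadratic differential $\phi_t$ on the $x$-sphere. This has one pole at infinity, and in type $D_n$ a pole of order at most 2 at $x=0$. The space $M^\circ$ is a finite cover of the moduli space of such differentials, and $\Ga$ is the hat-homology lattice of \cite{BS}. The flow \eqref{flow} is the affine deformation of the flat surface. A closed saddle connection can only encircle the double pole, and its class is radical.

\begin{lem}
\label{quad}
In these types, let $t$ be generic. Every class in $\cB_t$ is proportional to the class of a saddle connection. In type $A_2$, every saddle connection has $N=1$.
\end{lem}

\begin{proof}
Let $\th=\arg Z_t(\ga)$. If there is no saddle connection of phase $\th$, the surface is a union of half-planes and strips in that direction \cite[\S3--\S4]{BS}. The flow then only shears the strips, so it extends to $s=0$ with limit in $M^\circ$. As the mass of $\ga$ tends to zero, Lemma \ref{bounds}(a) gives $N(t,\ga)=0$.

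In type $A_2$, let $\ga$ be a saddle connection. The flow exists for all $s>0$, and $\ga$ becomes arbitrarily short compared with the other saddle connections. So $\hat t(s)$ leaves every compact subset of $M^\circ$, and accumulates at a nodal curve. Near this curve the shortest saddle connection is the vanishing cycle. Lemmas \ref{model} and \ref{local} give $N(t,\ga)=1$.
\end{proof}

\subsection{The wall-crossing rule}

\begin{thm}
\label{wall}
For each simple singularity the following hold.
\begin{itemize}
\item[\rm(a)] For generic $t$ we have $\cB_t=-\cB_t$, and each $\ga\in\cB_t$ is a vanishing cycle with $N(t,\ga)=1$.
\item[\rm(b)] At a simple point of a wall there are two possibilities. Either $\cB^+=\cB^-$ consists of at most two pairs $\pm\al,\pm\be$, which are orthogonal. Or $\cB^+,\cB^-$ are, in some order,
\[
\{\pm\al,\pm\be\}\quad\text{and}\quad\{\pm\al,\pm\be,\pm(\al+\be)\},
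\]
where $\an{\al,\be}=\pm1$ and $Z(\al),Z(\be)$ lie on the same ray.
\item[\rm(c)] For generic $t$ the set $\cB_t$ spans $\Ga$, and contains a class of mass at most $K|t|$, where $K$ is independent of $t$.
\end{itemize}
\end{thm}

\begin{proof}
We use induction on $n$. The case $n=1$ follows from Lemma \ref{model}. Let $n\ge2$. Lemma \ref{local} and part (c) for smaller ranks give:
\begin{itemize}
\item[$(*)$] If $t_*\in\Delta\setminus\{0\}$ and $\ep>0$, then for every generic $t$ close enough to $t_*$ the set $\cB_t$ contains a class of mass less than $\ep$.
\end{itemize}

{\it Step 1. Let $t\in M^\circ$, and suppose that $\Im(e^{-i\th}Z_t)$ is nonzero and takes rational values on $\Ga$. Then $|t(s)|/s$ is unbounded on $(s_0,1]$.}

Suppose instead that $|t(s)|\le K_1s$. We claim that $\hat t(s)$ has no limit point in $\Delta$. Otherwise, given $\ep>0$, choose $s$ with $\hat t(s)$ close to the limit point. Choose a generic $t'$ so close to $t$ that $t'(s)$ is close to $t(s)$. By $(*)$ some $\ga\in\cB_{t'}$ has
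\[
|Z_{t'(s)}(\ga)|\le2\ep|t(s)|\le2\ep K_1s .
\]
By \eqref{flow} this gives $|Z_{t'}(\ga)|\le2\ep K_1$. For small $\ep$ this contradicts Lemma \ref{bounds}(a) near $t$.

So $\hat t(s)$ stays in a compact subset of $M^\circ$. Hence $\Ga$ has a basis, depending on $s$, whose masses at $t(s)$ are $O(|t(s)|)$. The group $\Im(e^{-i\th}Z_{t(s)})(\Ga)$ is nonzero, cyclic and independent of $s$. Therefore $|t(s)|$ has a positive lower bound. Together with $|t(s)|\le K_1s$, this shows that $s_0>0$ and that $t(s)$ stays in a compact subset of $M^\circ$. This contradicts the maximality of the interval.

{\it Step 2. Parts\/ {\rm(a)} and\/ {\rm(b)}.} For $n=2$ they follow from Lemma \ref{quad}. Indeed a differential with three zeroes has either two saddle connections $\al,\be$ or three, $\al,\be,\al+\be$, and the two cases are exchanged at a wall \cite[\S12]{BS}.

Let $n\ge3$. For (a), let $t_0$ be generic and $\La=\Z\ga$ with $\ga$ primitive. For (b), let $t_0$ be a simple point of $W_\La$. Choose $\th$ with $Z_{t_0}(\La)\subset e^{i\th}\R$, and fix $A>0$. By Lemma \ref{bounds} there is a ball about $t_0$ in which the counts of classes in $\La$ of mass at most $A$ are constant, or depend only on the side of $W_\La$.

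As $\La$ has rank less than $n$, by (P2) we can choose $t$ in this ball such that $\Im(e^{-i\th}Z_t)$ vanishes on $\La$, is rational, and is nonzero. By Step 1 there are $s_k$ with $s_k/|t(s_k)|\to0$. We may suppose that $\hat t(s_k)\to t_*$. The periods of $\La$ at $\hat t(s_k)$ are $s_k/|t(s_k)|$ times those at $t$. So for some fixed large $k$, Lemma \ref{local} applies near $\hat t(s_k)$ to all classes in $\La$ whose mass at $t$ is at most $A$.

The flow and rescaling identify neighbourhoods of $t$ and $\hat t(s_k)$, preserving the counts. So we may move $t$ slightly, to a generic point in case (a) or a simple point of $W_\La$ in case (b), and compute the counts in the families of smaller rank. Part (a) follows by induction.

For (b), if $\La\subseteq\Ga_l$ for some $l$ we apply (b) for that singularity. Otherwise each $\La\cap\Ga_l$ has rank at most 1, and at most two are nonzero. These are orthogonal, and their counts do not jump. Thus (b) holds after discarding the classes of mass greater than $A$. As $A$ is arbitrary, (b) holds.

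{\it Step 3. Part\/ {\rm(c)}.} Follow a class $\ga\in\cB$ along a generic path in a compact subset of $M^\circ$. By (b), it leaves $\cB$ only by splitting as $\al+\be$, where $\al,\be\in\cB$ have masses adding up to that of $\ga$. Then follow $\al$ and $\be$, and so on. By Lemma \ref{bounds}(b) the total mass grows by at most a factor $e^{K\ell}$, where $\ell$ is the length of the path. By Lemma \ref{bounds}(a) there are only finitely many splittings. So at the end of the path $\ga$ is a sum of classes in $\cB$ of bounded mass.

Hence the span of $\cB$ is constant along generic paths. Near a nodal curve $\cB$ contains the vanishing cycle, by Lemmas \ref{model} and \ref{local}. So the span is $\Ga$, by (P1). It is enough to prove the mass bound for $|t|=1$. Near $\Delta$ it follows from $(*)$. The remaining generic points can be joined to a fixed one by generic paths of bounded length in a compact subset of $M^\circ$, and the bound follows.
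\end{proof}

\section{Comparison with stability conditions}
\label{s7}

\subsection{Statement of the result}

Let $Q$ be a Dynkin quiver of the same type as $P_0$, and $\cD(Q)$ the finite-dimensional derived category of its 3-Calabi--Yau Ginzburg algebra. Let $\Stab^\circ(Q)$ be the principal component of its space of stability conditions \cite{Br}. The following facts are known \cite{KY,QW,BMR}.
\begin{itemize}
\item[(S1)] Each heart occurring in $\Stab^\circ(Q)$ is the module category of the Jacobian algebra of a quiver with potential mutation equivalent to $Q$, and every such quiver occurs. The quiver has no loops, 2-cycles or multiple arrows, and is determined by the Euler form on the simple objects. The number of indecomposable modules is the number of positive roots.
\item[(S2)] Rotate the half-plane which defines the heart. The stable objects are exactly those which are simple when they reach its boundary. When a simple object of class $\al$ leaves the half-plane, $\al$ is replaced by $-\al$. Each other simple class $\be$ is replaced by $\be+\al$ if there is an arrow between them in one fixed direction, and is otherwise unchanged.
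\item[(S3)] A full subquiver is mutation equivalent to a disjoint union of Dynkin quivers. The modules supported on it form the corresponding heart.
\end{itemize}
So for a good class the Donaldson--Thomas invariant \cite{KS} is 1 if the class contains a stable object, and 0 otherwise. We call such a class {\it stable}. Our second main result is:

\begin{thm}
\label{thmB}
Let $P_0$ be a simple singularity of rank $n\ge2$. There is an isomorphism $K(\cD(Q))\cong\Ga$, matching the Euler and intersection forms up to sign, and a holomorphic family $\si_t\in\Stab^\circ(Q)$ on the universal cover of $M^\circ$ with central charges $Z_t$, such that for every $t$ and every good class $\ga$
\[
N(t,\ga)=\begin{cases}1&\text{if $\ga$ is $\si_t$-stable,}\\0&\text{otherwise.}\end{cases}
\]
\end{thm}

Stable classes are not radical, as the quivers are connected. So Theorem \ref{thmA} and Corollary \ref{corA} apply to them. For every admissible metric, a good stable class contains SL cycles of total weight 1. If a good, non-radical class is not stable but contains an embedded SL sphere, then it also contains an SL cycle which is not embedded.

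The proof of Theorem \ref{thmB} occupies the rest of the paper.

\subsection{Reduction to one point}

Call a generic $t_0$ a {\it base point\/} if, for some isomorphism $K(\cD(Q))\cong\Ga$ as above, there is $\si_0\in\Stab^\circ(Q)$ with central charge $Z_{t_0}$ whose set of stable classes is $\cB_{t_0}$.

\begin{prop}
\label{prop}
If there is a base point then Theorem {\rm\ref{thmB}} holds.
\end{prop}

\begin{proof}
The stable classes obey the rule of Theorem \ref{wall}(b). For at a simple point of $W_\La$ the stable objects with class in $\La$ are, up to shift, simple in one heart. So there are at most two, and by (S1) and (S3) they generate the modules over a quiver of type $A_1$, $A_1\times A_1$ or $A_2$.

Consider pairs $(t,\si)$, with $t$ in the universal cover of $M^\circ$ and $\si$ of central charge $Z_t$. Let $\mathcal W$ be the connected component containing $(t_0,\si_0)$. We claim that at each generic point of $\mathcal W$ the set of stable classes is $\cB_t$.

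Suppose the two sets differ at $\ga$, and follow a generic path back to $(t_0,\si_0)$. Along the path, classes in either set have mass at least some $c>0$, and the logarithm of the mass has bounded derivative. This holds for $\cB_t$ by Lemma \ref{bounds}, and for the stable classes because only finitely many occur. The sets continue to differ at $\ga$ until we reach a wall at which $\ga=\al+\be$ jumps in exactly one of them. By Theorem \ref{wall}(b), beyond this wall they differ at one of $\al$, $\be$, $\al-\be$. Each of these has mass at most $|Z(\ga)|-c$. We continue with that class. This can happen only finitely often, so the sets differ at $t_0$, a contradiction.

By Lemma \ref{bounds}(b), the stable classes at generic points of $\mathcal W$ therefore satisfy $\|\ga\|\le K|Z_t(\ga)|$, with $K$ locally uniform in $t$. By Bridgeland's deformation theorem \cite[Th.~7.1]{Br}, each such $\si$ extends over a neighbourhood of $t$ of locally uniform size. So $\mathcal W$ is a covering space of the universal cover of $M^\circ$, and defines the family $\si_t$. The formula for $N$ holds for generic $t$ by Theorem \ref{wall}(a). It extends to any $t$ at which $\ga$ is good, since both sides are locally constant there.
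\end{proof}

In types $A_n$ with $n\ge2$ and $D_n$ with $n\ge5$, a base point is easy to find. As $Q$ is acyclic, there is an open set of stability conditions whose only stable objects are the shifts of the $n$ simple modules. By \cite[Th.s 1.3 and 1.4]{BS} a generic one corresponds to some $\phi_t$, compatibly with periods and intersection forms, and its stable objects correspond to the non-closed saddle connections. By Lemma \ref{quad} and Theorem \ref{wall}(a), $\cB_t$ is contained in these $n$ pairs of classes. It spans $\Ga$, so it contains them all.

\subsection{Types $D_4$, $E_6$ and $E_8$}
\label{s73}

Let $P=y^3-p(x)$, where $p$ has degree $m$ and is close to a polynomial with distinct real roots. The metric $|p|^{2/3}|\d x|^2$ on $\C$ is complete and flat, with cone angle $8\pi/3$ at each root. Consecutive roots are joined by straight segments $e_1,\dots,e_{m-1}$, which meet at angles close to $4\pi/3$ on both sides. So their union $E$ is a geodesic in a simply connected space of nonpositive curvature, and the distance to $E$ is a convex function.

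The curve $C$ retracts onto the preimage of $E$, which contains three lifts of each $e_j$. Thus $\Ga=\bigoplus_j\Ga^j$, where $\Ga^j$ has rank 2 and is spanned by the six differences of two lifts of $e_j$. Call these six classes {\it roots}. Put $\ze=e^{i\pi/3}$. The symmetry $y\mapsto\ze^2y$ makes $\Ga$ a $\Z[\ze]$-module on which $Z$ is linear, and the roots in $\Ga^j$ are the classes $\ze^k\al_j$. We choose the $\al_j$ so that their periods have equal arguments when $p$ is real.

By (P2) the $Z(\al_j)$ are local coordinates on the space of such $P$. Since $\mathbb Q(\ze)\cap\R=\mathbb Q$, we may choose $P$ to be generic.

\begin{prop}
\label{cubic}
For this $P$, the set $\cB$ is the set of roots.
\end{prop}

\begin{proof}
Suppose $\ga\in\cB$ is not a root, and write $Z(\ga)=Ae^{i\th}$ with $A>0$. As $P$ is generic, no root has phase $\th$. Let $\rho|\d x|^2$ be a smooth metric equal to $|p|^{2/3}|\d x|^2$ outside the $\ep$-neighbourhood of the zeroes of $p$, and set
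\[
h_\ep=\rho|\d x|^2+\rho^{-1}\bigl|\d y-y\,\pd_x(\log\rho)\,\d x\bigr|^2 .
\]
Outside this neighbourhood we have local coordinates $\xi=\int p^{1/3}\d x$ and $\eta=e^{-i\th}p^{-1/3}y$, up to opposite rotations. In them $h_\ep$ is Euclidean, $e^{-i\th}\Om_Y=\d\xi\w\d\eta$, and $C$ consists of three planes $\eta={\rm const}$.

We first check that we may use $h_\ep$ to count discs. By Theorem \ref{wall}(a) the class $\ga$ is not radical, so its discs meet a fixed compact set. Where $r=\rho^{-1/2}|y|$ is large, $h_\ep$ has bounded geometry on the scale $1/r$. By (D1), passing from $r$ to $2r$ requires of order $r^2$ disjoint balls, each containing area of order $r^{-2}$. So each doubling of $r$ costs a definite area. Where $r$ is bounded, so does each unit of distance in the $x$-plane. Hence discs of area $A$ meeting the fixed set stay in a compact set. Take a standard metric equal to $h_\ep$ on a large enough compact set. Since $N\ne0$, there is a $J(h_\ep,\th)$-disc $f$ in the class $\ga$.

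Write $\xi=\xi_1+i\xi_2$ and $\eta=\eta_1+i\eta_2$. In the flat region $\xi_1+i\eta_1$ and $\xi_2-i\eta_2$ are holomorphic on the disc. As $\eta$ is locally constant on the boundary, $\xi$ is harmonic with zero normal derivative. So the distance from $x\circ f$ to $E$ is subharmonic where it exceeds $\ep$, also after reflection in the boundary. If its maximum exceeded $\ep$, it would be constant. Then $\eta$ would be harmonic on the whole disc and constant on the boundary, and $f$ would be constant. Therefore $x\circ f$ stays within distance $\ep$ of $E$.

Fix $j$, and choose the coordinates so that $e_j$ is the real interval $[0,\ell]$. Since no root has phase $\th$, the values of $\eta_2$ on the three sheets differ by at least some $c>0$ independent of $\ep$. Let $\chi(\xi_1)$ be a cutoff function supported in $(\ell/4,3\ell/4)$ and equal to 1 on $[\ell/3,2\ell/3]$. On its support $|\xi_2|\le\ep$. Integrating by parts gives
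\[
\int\chi^2|\d\eta_2|^2=\int\chi^2|\d\xi_2|^2\le4\ep^2\int|\d\chi|^2\le K\ep^2A .
\]
Also $\int\chi^2|\d\xi_1|^2\le2A$. By the coarea formula, there is a regular level set of $\xi_1$ in $[\ell/3,2\ell/3]$ on which the total variation of $\eta_2$ is $O(\ep)$. For small $\ep$, each arc of this level set has both ends on the same sheet. The boundary of $f$ crosses the level in opposite directions at the two ends. So the component of $\ga$ in $\Ga^j$ is zero. This holds for all $j$, which is absurd.

Thus $\cB$ consists of roots. It spans $\Ga$, so it meets each $\Ga^j$. It is invariant under $-1$ and $\ze^2$, so it contains all the roots.
\end{proof}

Next we compute the intersection form, taking $p$ real. At the point of $C$ over the common end of $e_j$ and $e_{j\pm1}$, six half-edges meet, lying alternately over the two segments. Number them cyclically $r=0,\dots,5$. The outward period along the $r$th has direction $\ze^{4r}$, up to a common factor. So a root $\al\in\Ga^j$ which enters along 0 and leaves along 2 has the same phase as the root $\al'\in\Ga^{j\pm1}$ which enters along 3 and leaves along 5. The root $\ze^2\al$ runs from 2 to 4, and $\ze^2\al'$ runs from 5 to 1. Counting crossings gives
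\[
\an{\al_j,\ze^2\al_j}=1,\qquad\an{\al_j,\ze^2\al_{j\pm1}}=-1,\qquad\an{\al_j,\al_{j\pm1}}=0 .
\]
The form is invariant under $\ze$, and non-adjacent summands are orthogonal.

So the basis $\al_j,\ze^2\al_j$ defines a ladder of oriented squares. This quiver is mutation equivalent to $D_4,E_6,E_8$ for $m=3,4,5$ respectively \cite{Sc}. Take a heart with this quiver, and let $\si_0$ have central charge $Z$ on it. We choose the overall direction of the arrows so that in (S2), when $\al_j$ leaves the half-plane, $\ze^2\al_j$ is replaced by $\ze^2\al_j+\al_j=\ze\al_j$ and $\ze^2\al_{j\pm1}$ is unchanged.

Rotate the half-plane anticlockwise. The $\al_j$ leave first, and no two of them are joined by an arrow. Afterwards the simple classes are $\ze\al_j$ and $\ze^3\al_j$, which is the original basis multiplied by $\ze$. So the same step repeats, and by (S2) the stable classes are exactly the roots. By Proposition \ref{cubic}, $P$ is a base point.

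\subsection{Type $E_7$}

We deduce this case from type $E_8$. Let $t_*$ be a point of the $E_8$ family at which the curve has an $E_7$ singularity, with vanishing lattice $\Ga'$. Fix a generic point $\tau$ of the $E_7$ family. By (P3) there are generic $t_k\to t_*$ with local parameters $\la_k\cdot\tau$, where $\la_k\to0$.

By Lemma \ref{local}, the classes in $\cB_{t_k}$ of mass less than $\ep$ are the classes in $\cB_\tau$ of mass less than $\ep/\la_k$. The size of $\cB_{t_k}$ is bounded by (S1), so $\cB_\tau$ is finite. For large $k$, each $\si_{t_k}$-stable class therefore either has mass at least $\ep$, or lies in $\cB_\tau$ and has mass $O(\la_k)$. Call the latter classes {\it light}.

Choose a heart of $\si_{t_k}$ whose boundary line makes a definite angle with every stable period. Then the composition factors of a light stable object have mass $O(\la_k)$, and so are light. As $\cB_\tau$ spans $\Ga'$, the light simple objects give a basis of $\Ga'$. They span a full subquiver $Q'$ with seven vertices. Conversely, stable modules supported on $Q'$ have bounded length, and so are light. Thus $\cB_\tau$ is the set of stable classes of the heart of $Q'$ with central charge $Z_\tau$.

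It remains to show that $Q'$ is mutation equivalent to $E_7$. If it were disconnected, $\cB_\tau$ would lie in the union of two orthogonal summands of $\Ga'$. By Step 3 of the proof of Theorem \ref{wall}, this would persist along all generic paths. Then every vanishing cycle would lie in one of the summands, and the monodromy would preserve each, contradicting (P1). So by (S3), $Q'$ has type $A_7$, $D_7$ or $E_7$.

There is a quadratic refinement $q$ of the intersection form on $\Ga'/2\Ga'$ which equals 1 on all vanishing cycles \cite{AGV}. So $q=1$ on the simple classes, and this is preserved by the mutations in (S2). In each of the three types the radical of the form modulo 2 is spanned by a sum of mutually orthogonal vertices of the Dynkin diagram. The number of these vertices is four for $A_7$, two for $D_7$ and three for $E_7$. So $q$ is nonzero on the radical only in type $E_7$. Since $\Ga'$ is the vanishing lattice of type $E_7$, so is the type of $Q'$.

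Hence $\tau$ is a base point. By Proposition \ref{prop}, this completes the proof of Theorem \ref{thmB}.

\end{document}
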